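\documentclass[12pt]{amsart}
\usepackage{amssymb,esint,hyperref}
\usepackage[letterpaper,margin=1.1in]{geometry}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Cp}[1]{C^{#1}_{\mathrm{par}}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\title[Two-phase problem for caloric measure]{Free boundary regularity in the two-phase problem for caloric measure on arbitrary open sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider two disjoint open sets in space-time whose caloric measures differ by a density with $\alpha$-H\"older continuous logarithm. Earlier work on this problem identified the subsequential blowups of the boundary, under doubling and thickness hypotheses. With no hypothesis on the sets, we prove that an open dense part of the free boundary, of full caloric measure, is locally a parabolic $C^{1+\alpha}$ graph. It is smooth if the density is. At every point where the measures vanish to finite order, the boundary has a unique blowup. The singular points of finite order are covered by countably many graphs and have parabolic codimension at least two. There are no points of infinite order if the measures are doubling. If $\alpha\geq 1/2$, doubling is not needed: such points occur only on components of time slices where both Green functions vanish identically. The proof builds on the use of almost harmonic jump functions and Weiss type functionals by Badger, Engelstein, and Toro.
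\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Caloric measure represents solutions of the Dirichlet problem for the heat equation. Given an open set $\Omega\subset\RR^n\times\RR$ and a pole $P\in\Omega$, it is the exit distribution $\omega$ of Brownian motion (with generator $\Delta$) that starts at $P$ and runs backward in time. The density $u$ of the expected occupation measure is the Green function, extended by zero. By Dynkin's formula, $(\Delta+\partial_t)u=\omega$ away from $P$, however rough $\Omega$ may be. Now take disjoint open sets $\Omega^+$ and $\Omega^-$, with caloric measures $\omega^\pm$ and Green functions $u^\pm$. Suppose that the two measures are mutually absolutely continuous in some region, and put
$$h=\frac{d\omega^-}{d\omega^+}.$$
The \emph{two-phase problem for caloric measure} asks what regularity of $h$ says about the common boundary of $\Omega^+$ and $\Omega^-$.

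In this paper we treat the case of H\"older continuous $\log h$. We obtain uniqueness of blowups (Theorem \ref{t:unique}), optimal regularity of the regular set (Theorem \ref{t:regular}), and higher order rectifiability of the singular set (Theorem \ref{t:singular}). The main difficulty is that, on general open sets, nothing prevents $\omega^\pm$ \emph{a priori} from vanishing to infinite order at a point. We resolve this for $\alpha\geq1/2$ (Theorem \ref{t:nondeg}).

\subsection{Background and statement of main results}

For harmonic measure, the problem goes back to Kenig and Toro \cite{KT}. The H\"older case is described by the following result, which also draws on \cite{BET17}.

\begin{introthm}[see Engelstein \cite{E16}; Badger, Engelstein, Toro \cite{BET}]
Let $\Omega^\pm\subset\RR^n$ be complementary NTA domains whose harmonic measures satisfy $\log h\in C^{0,\alpha}$. Then the boundary has a unique blowup at every point. It is a $C^{1,\alpha}$ hypersurface outside a closed set, and this set lies in countably many $C^{1,\beta}$ manifolds of dimension at most $n-3$, for every $\beta<\alpha/2$.
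\end{introthm}

For caloric measure, the one-phase problem was studied by Engelstein \cite{E17}. The closest result on the two-phase problem is the following, which we state informally and do not use.

\begin{introthm}[see Mourgoglou, Puliatti \cite{MP}]\label{intro:b}
Let $\Omega^\pm$ be disjoint domains that satisfy suitable regularity and thickness conditions and have mutually absolutely continuous caloric measures. Then the tangent measures of $\omega^\pm$ are flat almost everywhere. If moreover $\omega^\pm$ are doubling and $\log h\in\mathrm{VMO}(d\omega^+)$, then at every point the tangent measures are associated with adjoint caloric polynomials.
\end{introthm}

Badger and Jeznach \cite{BJ} showed that singular blowups do occur in this setting. Theorem \ref{intro:b} leaves open whether blowups are unique, whether the flat points form a regular graph, and how the singular points are arranged. To our knowledge these questions had not been answered for H\"older or even smooth data.

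We need some notation. For $X=(x,t)\in\RR^n\times\RR$, $n\geq1$, let $\|X\|=\max(|x|,|t|^{1/2})$ and $r\cdot X=(rx,r^2t)$. The open balls of this metric are cylinders $C(X,r)$, and $C_r=C(0,r)$. Degrees of polynomials and orders of derivatives are parabolic, so $t$ and $\partial_t$ count twice. A function $f$ is of class $\Cp{k+\alpha}$ if, locally uniformly in $Y$, it agrees with a polynomial of degree at most $k$ up to $O(\|X-Y\|^{k+\alpha})$. On open sets this is the usual space $C^{k+\alpha,(k+\alpha)/2}_{\mathrm{loc}}$.

Our only hypothesis is the following.

\medskip
\noindent\textbf{(H)} \emph{The set $U\subset\RR^{n+1}$ is open and $0<\alpha<1$. The functions $u^\pm\in L^1_{\mathrm{loc}}(U)$ are nonnegative, $u^+u^-=0$, and $\omega^\pm=(\Delta+\partial_t)u^\pm$ are nonnegative measures in $U$. Moreover $\omega^-=h\,\omega^+$, where $\log h$ is locally $\alpha$-H\"older continuous with respect to $\|\cdot\|$ on $\Gamma:=U\cap\spt\omega^+$.}
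\medskip

All but the last sentence of (H) holds for the Green functions of any two disjoint open sets, provided $U$ avoids the poles. Poles at infinity are covered too. We sort the points of $\Gamma$ by the local dimension of $\omega^+$:
$$\Gamma_d=\Big\{Q\in\Gamma:\lim_{r\downarrow0}\frac{\log\omega^+(C(Q,r))}{\log r}=n+d\Big\},\qquad d=1,2,\dots,\infty.$$

\begin{theorem}[uniqueness of blowups]\label{t:unique}
Assume \textup{(H)}. Then $u^\pm$ have continuous representatives, $\Gamma$ is the union of the sets $\Gamma_d$, and $\Gamma_1\cup\dots\cup\Gamma_d$ is relatively open in $\Gamma$ for each $d<\infty$. For every $d<\infty$ and $Q\in\Gamma_d$, there is a nonzero homogeneous adjoint caloric polynomial $p^{(Q)}$ of degree $d$ such that
\begin{equation}\label{e:main}
\big|h(Q)u^+(X)-u^-(X)-p^{(Q)}(X-Q)\big|\leq C\|X-Q\|^{d+\alpha}
\end{equation}
near $Q$. This estimate is locally uniform in $Q\in\Gamma_d$, and $Q\mapsto p^{(Q)}$ is locally $\alpha$-H\"older on $\Gamma_d$. If $\Gamma_d\ni Q_i\to Q$ and $r_i\downarrow0$, then
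$$r_i^{-1}\cdot(\Gamma-Q_i)\to\{p^{(Q)}=0\}\quad\text{in the Attouch--Wets topology}.$$
Finally, $r^{-n-d}\omega^-(C(Q,r))$ has a positive and finite limit as $r\downarrow0$.
\end{theorem}

\begin{theorem}[the regular set]\label{t:regular}
Assume \textup{(H)}. Then $\Gamma_1$ is dense in $\Gamma$ and $\omega^\pm(\Gamma\setminus\Gamma_1)=0$. Near each point of $\Gamma_1$, after a rotation in $x$, the set $\Gamma$ is a graph $x_n=\varphi(x_1,\dots,x_{n-1},t)$ with $\varphi\in\Cp{1+\alpha}$. If $h$ is the restriction of a $\Cp{k+\alpha}$ function, $k\geq1$, then $\varphi\in\Cp{k+1+\alpha}$.
\end{theorem}

\begin{theorem}[the singular set]\label{t:singular}
Assume \textup{(H)}. Let $Q_0\in\Gamma_d$ with $2\leq d<\infty$. Choose coordinates $x=(y,z)\in\RR^j\times\RR^{n-j}$ in which $\{e\in\RR^n:\partial_ep^{(Q_0)}\equiv0\}=\RR^j\times\{0\}$. Then the following holds near $Q_0$.
\begin{enumerate}
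\item If $p^{(Q_0)}$ does not depend on $t$, then $j\leq n-2$ and $\Gamma_d$ lies in a graph $z=\varphi(y,t)$ with $\varphi\in\Cp{1+\alpha}$.
\item If $p^{(Q_0)}$ depends on $t$, then $j\leq n-1$ and $\Gamma_d$ lies in a graph $z=\varphi(y)$, $t=\psi(y)$ with $\varphi\in C^{1,\alpha}$ and $\psi\in C^{2,\alpha}$. Any two points of $\Gamma_d$ satisfy $|t-t'|\leq C|y-y'|^{2+\alpha}$.
\end{enumerate}
In particular, $S=\bigcup_{2\leq d<\infty}\Gamma_d$ has $\sigma$-finite $n$-dimensional parabolic Hausdorff measure. The times at which points of the second kind occur form a set of Hausdorff dimension at most $(n-1)/(2+\alpha)$.
\end{theorem}

\begin{theorem}[nondegeneracy]\label{t:nondeg}
Assume \textup{(H)}.
\begin{enumerate}
\item If $\omega^+$ is locally doubling, then $\Gamma_\infty=\emptyset$.
\item If $\alpha\geq1/2$ and $Q=(x_0,t_0)\in\Gamma_\infty$, then $u^+$ and $u^-$ vanish identically on the connected component of $Q$ in $U\cap\{t=t_0\}$.
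\end{enumerate}
\end{theorem}

Thus in the doubling setting of Theorem \ref{intro:b}, and for every $\alpha>0$, Theorems \ref{t:unique}--\ref{t:singular} describe every point of the free boundary. For $\alpha\geq1/2$ it is enough that heat reaches each time slice.

\begin{corollary}\label{c:domains}
Let $u^\pm$ be Green functions of disjoint open sets $\Omega^\pm$, and assume \textup{(H)} with $\alpha\geq1/2$. Suppose that each component of each time slice of $U$ contains a point where $u^+$ or $u^-$ is positive. Then
$$U\cap\partial\Omega^+\cap\partial\Omega^-=\Gamma=\Gamma_1\cup S.$$
In particular, the common boundary has a unique blowup at every point of $U$. It is locally a $\Cp{1+\alpha}$ graph outside a relatively closed set of parabolic dimension at most $n$.
\end{corollary}

\begin{remark}[sharpness]
The exponent in Theorem \ref{t:regular} is optimal. Indeed, if two positive solutions vanish on opposite sides of a $\Cp{1+\alpha}$ graph, then $h=|\nabla u^-|/|\nabla u^+|$ has $\alpha$-H\"older logarithm, by boundary gradient estimates and the Hopf lemma.

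The positive and negative parts of any adjoint caloric function satisfy (H) with $h=1$. The examples $x_1x_2$ and $x_1^2-2t$ attain the bounds on $j$ in Theorem \ref{t:singular}. A Tychonoff solution that is odd in $x_1$ shows that the alternative in Theorem \ref{t:nondeg}(2) can occur.

When $\alpha<1/2$ and $\omega^+$ is not doubling, we prove only that $\Gamma_\infty$ is relatively closed, nowhere dense in $\Gamma$, and null for $\omega^\pm$.
\end{remark}

\begin{remark}[fast reaction limits]
Let $A,B$ be positive H\"older functions. Suppose that $a_k,b_k\geq0$ solve
$$(\partial_t-\Delta)a_k=-kAa_kb_k,\qquad(\partial_t-\Delta)b_k=-kBa_kb_k,$$
and converge in $L^1_{\mathrm{loc}}$ to $a,b$ as $k\to\infty$. Then $ka_kb_k$ converges to a Radon measure, and $ab=0$ by Fatou's lemma. After time reversal, $a,b$ satisfy (H) with $h=B/A$. So our theorems also describe the limiting reaction interface.
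\end{remark}

\subsection{Jump functions, a Weiss type formula, and strategy of the proof}

Our starting point is the idea of \cite{E16,BET}. Freeze $h$ at a point $Q$ and form the \emph{jump function} $v^{(Q)}=h(Q)u^+-u^-$. It solves the equation up to an error $(h(Q)-h)\omega^+$ that is small near $Q$. Although $v^{(Q)}$ minimizes no energy, it can therefore be studied with tools made for exact solutions. In \cite{BET} these are a Weiss functional and an epiperimetric inequality, which expresses the gap between the possible homogeneities.

At points of finite order we use that gap directly, through Taylor polynomials of caloric approximations to $v^{(Q)}$. This follows the tradition of Bers \cite{Bers}, Han \cite{Han}, and Han and Lin \cite{HL}; see also \cite{KLS} for elliptic equations with a jump across the nodal set. No exponent is lost, and no boundary Harnack inequality is needed. For higher regularity we replace the constant $h(Q)$ by a polynomial-like multiplier, in the spirit of De Silva and Savin \cite{DS}.

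At points of infinite order a single jump function is not enough. We freeze $h$ separately in each cylinder of a covering, approximate each jump function by a caloric function, and glue the results. This gives a smooth function $V$ that is comparable to $u^+-u^-$ up to a small error and is almost caloric at every point. We then apply Weiss's parabolic functional \cite{Weiss} (compare \cite{Poon}) to $V$, with a homogeneity that varies with the scale. The variation produces a positive term, which absorbs the error of $V$ when $\alpha\geq1/2$.

The integrated formula is a Carleman inequality with convexified Gaussian weight, of the kind used in \cite{EF,KoT}. The conclusion of Theorem \ref{t:nondeg}(2) is modeled on the results of \cite{AV,Fer} for linear equations. Jeznach \cite{Jez} approximates rough coefficients at a scale reciprocal to the frequency, as we do. The exponent $1/2$ also appears in the recent unique continuation theorem \cite{Half} for scalar conductivities. None of these results applies here, since our equation has a measure on its right-hand side.

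\subsection{Plan of the paper}

In \S\S\ref{s:approx} and \ref{s:start}, we prove two approximation lemmas and apply the first to jump functions. In \S\S\ref{s:blowup}--\ref{s:higher}, we study points of finite order and prove Theorems \ref{t:unique}--\ref{t:singular}. In \S\ref{s:weiss}, we prove Theorem \ref{t:nondeg} and Corollary \ref{c:domains}. The appendix contains two standard lemmas.

\section{Approximation by caloric functions}\label{s:approx}

From now on we reverse time, so that adjoint caloric functions become caloric, and we write $H=\Delta-\partial_t$. The symbols $\nabla$ and $\dv$ refer to the space variables. We use the following classical facts (see e.g.\ \cite{Lie}).

If $g$ is caloric in $C_r$, then its derivatives of order $i$ are bounded in $C_{r/2}$ by $C_ir^{-i}\sup|g|$. The homogeneous terms of its Taylor series are caloric. If $w\geq0$ is locally integrable and $Hw\geq0$, then $w$ is locally bounded and
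\begin{equation}\label{e:sub}
\sup_{C_r}w^2\leq C\fint_{C_{2r}}w^2,\qquad (Hw)(C_r)\leq Cr^n\sup_{C_{2r}}w.
\end{equation}
A nonzero caloric polynomial $p$ takes both signs in every neighborhood of each of its zeros, by the strong maximum principle. Also $p(\cdot,0)\not\equiv0$, because $p=e^{t\Delta}p(\cdot,0)$.

\begin{lemma}\label{l:replace}
Let $v,w,f$ be bounded functions and $F$ a bounded vector field in $C_r$, with $w\geq0$ and $Hw\geq0$. Suppose that
$$Hv=a\,Hw+f+\dv F,\qquad|a|\leq\delta\ \text{ on }\spt Hw.$$
Then there is a caloric function $g$ in $C_r$ such that, almost everywhere in $C_r$,
$$|v-g|\leq\delta\sup w+Cr^2\sup|f|+Cr\sup|F|.$$
\end{lemma}

\begin{proof}
Extend $f$ and $F$ by zero. The heat kernel and its gradient have $L^1(dx)$ norms $1$ and $Ct^{-1/2}$ at time $t$. So the heat potential of $f+\dv F$ is bounded in $C_r$ by $Cr^2\sup|f|+Cr\sup|F|$. Adding it to $v$, we may assume that $f=0$ and $F=0$.

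Let $r'<r$, and let $v_\epsilon,w_\epsilon$ be mollifications by a nonnegative kernel. For small $\epsilon$ we have $|Hv_\epsilon|\leq\delta Hw_\epsilon$ in $C_{r'}$. Let $g_\epsilon,k_\epsilon$ be caloric in $C_{r'}$ and equal to $v_\epsilon,w_\epsilon$ on its parabolic boundary. The two functions $\delta(w_\epsilon-k_\epsilon)\pm(v_\epsilon-g_\epsilon)$ are subcaloric and vanish on that boundary. Hence
$$|v_\epsilon-g_\epsilon|\leq\delta(k_\epsilon-w_\epsilon)\leq\delta\sup w.$$
Since $|g_\epsilon|\leq\sup|v|$, we may pass to a subsequential limit as $\epsilon\to0$ and $r'\to r$.
\end{proof}

\begin{lemma}\label{l:taylor}
Let $\beta>0$ be a noninteger, and let $v$ be continuous in $C_1$ with $|v|\leq K$. Suppose that for each $r\leq1$ there is a caloric function $g$ with $|v-g|\leq Kr^\beta$ in $C_r$. Then there is a caloric polynomial $P$ of degree less than $\beta$, with coefficients bounded by $CK$, such that
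$$|v(X)-P(X)|\leq CK\|X\|^\beta\quad\text{in }C_1.$$
Here $C=C(n,\beta)$.
\end{lemma}

\begin{proof}
Let $g_j$ correspond to $r=2^{-j}$. Then $f_j=g_{j+1}-g_j$ is caloric and bounded by $2K2^{-j\beta}$ in $C_{2^{-j-1}}$. Put $b=\lfloor\beta\rfloor$, and let $\mathsf T$ denote the Taylor polynomial of degree $b$ at the origin. The coefficients of degree $i$ in $\mathsf Tf_j$ are bounded by $CK2^{-j(\beta-i)}$. So $P=\mathsf Tg_0+\sum_j\mathsf Tf_j$ converges and has coefficients bounded by $CK$.

If $2^{-J-2}\leq\|X\|<2^{-J-1}$ with $J\geq0$, write
$$v-P=(v-g_J)+(g_0-\mathsf Tg_0)+\sum_{j<J}(f_j-\mathsf Tf_j)-\sum_{j\geq J}\mathsf Tf_j.$$
At $X$, the first two terms are at most $CK2^{-J\beta}$. The two sums are at most
$$CK\sum_{j<J}2^{-j\beta}2^{(j-J)(b+1)}+CK\sum_{j\geq J}2^{-j\beta}2^{(j-J)b}\leq CK2^{-J\beta},$$
because $b<\beta<b+1$. The estimate is trivial for $\|X\|\geq1/2$, and it holds at $X=0$ by continuity.
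\end{proof}

\section{Start of the proof of the main theorems}\label{s:start}

Assume (H), with time reversed, so that $Hu^\pm=\omega^\pm$. Put $u=u^+-u^-$. The function $|u|=u^++u^-$ is subcaloric, hence locally bounded.

We work near an arbitrary point of $U$. After a translation, a dilation, and multiplication of $u$ by a constant, we may assume that $\overline{C_4}\subset U$ and $|u|\leq1$ in $C_4$. By McShane's formula, $h$ extends from $\Gamma\cap\overline{C_4}$ to $C_4$ so that
\begin{equation}\label{e:h}
\Lambda^{-1}\leq h\leq\Lambda,\qquad|h(X)-h(Y)|\leq\Lambda\|X-Y\|^\alpha.
\end{equation}
Unless otherwise stated, constants depend on $n$, $\alpha$, $\Lambda$, and the degree $d$ under consideration.

For $Q\in C_4$, not necessarily in $\Gamma$, define
$$v^{(Q)}=h(Q)u^+-u^-,\qquad M(Q,r)=\sup_{C(Q,r)}|u|.$$
Then $\Lambda^{-1}|u|\leq|v^{(Q)}|\leq\Lambda|u|$ and $Hv^{(Q)}=(h(Q)-h)Hu^+$. By Lemma \ref{l:replace}, whenever $C(Q,r)\subset C_4$ there is a caloric function $g$ with
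\begin{equation}\label{e:almost}
|v^{(Q)}-g|\leq\Lambda r^\alpha M(Q,r)\quad\text{in }C(Q,r).
\end{equation}

\begin{lemma}
The function $u$ has a continuous representative, and $\Gamma\subset\{u=0\}$.
\end{lemma}

\begin{proof}
We have $u=\Phi(v^{(Q)})$, where $\Phi(s)=s^+/h(Q)-s^-$ is $\Lambda$-Lipschitz. By \eqref{e:almost}, $u$ is within $\Lambda^2r^\alpha$ of a continuous function almost everywhere in $C(Q,r)$. Since $r$ is arbitrary, the essential oscillation of $u$ at $Q$ is zero. This holds for every $Q$, which proves continuity.

On the open set $\{u<0\}$ we have $u^+=0$, so $\omega^+=0$. On $\{u>0\}$ we have $\omega^-=0$, so again $\omega^+=0$.
\end{proof}

Define the \emph{order} of $u$ at $Q\in U$ by
$$\ord(Q)=\sup\{\gamma\geq0:M(Q,r)=O(r^\gamma)\text{ as }r\downarrow0\}.$$

\section{Convergence to the blowup at points of finite order}\label{s:blowup}

\begin{proposition}\label{p:expand}
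The order is an integer or $\infty$, and it is upper semicontinuous. Let $d\geq0$ be an integer, and let $Q\in C_1$ satisfy $\ord(Q)\geq d$. Then there is a caloric polynomial $p$, homogeneous of degree $d$ and with coefficients bounded by $C$, such that
\begin{equation}\label{e:expand}
M(Q,r)\leq Cr^d\quad(r\leq1),\qquad|v^{(Q)}(Q+X)-p(X)|\leq C\|X\|^{d+\alpha}\quad(X\in C_1).
\end{equation}
We have $p\neq0$ if and only if $\ord(Q)=d$. In that case we write $p=p^{(Q)}$.
\end{proposition}

\begin{proof}
Suppose that $M(Q,r)\leq Kr^\gamma$ for $r\leq1$, and let $\beta\in(\gamma,\gamma+\alpha]$ be a noninteger. By \eqref{e:almost} and Lemma \ref{l:taylor}, there is a caloric polynomial $P$ of degree less than $\beta$, with coefficients bounded by $CK$, such that
\begin{equation}\label{e:step}
|v^{(Q)}(Q+X)-P(X)|\leq CK\|X\|^\beta.
\end{equation}
If $P\neq0$ and its lowest nonzero term has degree $i$, then $M(Q,r)$ is comparable to $r^i$ for small $r$. Hence $\ord(Q)=i$. If $\ord(Q)<\infty$, we can choose $\gamma$ and $\beta$ with $\beta>\ord(Q)$. This forces $P\neq0$, so $\ord(Q)$ is an integer.

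Now let $\ord(Q)\geq d$ and $\gamma\leq d$. Then $P$ has no terms of degree less than $d$, and $\beta<d+1$. So $P$ is zero or homogeneous of degree $d$, and \eqref{e:step} gives $M(Q,r)\leq CKr^{\min(\beta,d)}$. Start with $\gamma=0$ and $K=1$, and take $\beta\geq\gamma+\alpha/2$ at each step. After a number of steps that depends only on $d$ and $\alpha$, we reach $\gamma=d$. One more step, with $\beta=d+\alpha$, gives \eqref{e:expand}. The criterion for $p\neq0$ follows at once.

The first estimate in \eqref{e:expand} is uniform in $Q$. It therefore passes to limits of points $Q$, and $\{\ord\geq d\}$ is relatively closed.
\end{proof}

\begin{lemma}\label{l:dimension}
For $1\leq d\leq\infty$ we have $\Gamma_d=\Gamma\cap\{\ord=d\}$. In the open set $\{\ord<\infty\}$ we have $\Gamma=\{u=0\}$. If $Q\in\Gamma_d$ with $d<\infty$, then $r^{-n-d}\omega^-(C(Q,r))$ has a positive and finite limit.
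\end{lemma}

\begin{proof}
If $\ord(Q)=\infty$, then $\omega^+(C(Q,r))=O(r^\gamma)$ for every $\gamma$, by \eqref{e:sub}.

Suppose instead that $u(Q)=0$ and $\ord(Q)=d<\infty$. Then $d\geq1$ by \eqref{e:expand}. Put $p=p^{(Q)}$. Taking negative parts in \eqref{e:expand}, we see that $r^{-d}u^-(Q+r\cdot X)\to p^-(X)$ locally uniformly. So the measures $E\mapsto r^{-n-d}\omega^-(Q+r\cdot E)$ converge vaguely to $\omega_p=Hp^-$.

The measure $\omega_p$ is nonzero. Otherwise $p^-$ would be a nonnegative caloric function vanishing at the origin, so $p^-=0$ for $t\leq0$. Then $p\geq0$ for $t\leq0$ and $p(0)=0$, which forces $p\equiv0$.

By homogeneity $\omega_p(C_\rho)=\rho^{n+d}\omega_p(C_1)$ for all $\rho>0$. Hence $\omega_p(C_1)>0$ and $\omega_p(\partial C_1)=0$. It follows that $r^{-n-d}\omega^-(C(Q,r))\to\omega_p(C_1)$. In particular $Q\in\Gamma$, and the local dimension of $\omega^+$ at $Q$ is $n+d$.
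\end{proof}

\begin{lemma}\label{l:compatible}
Let $d<\infty$ and $Q,Q'\in\Gamma_d\cap C_1$, with $\rho=\|Q-Q'\|\leq1/2$. For every derivative $D$ of order $i\leq d$,
\begin{equation}\label{e:compatible}
\big|Dp^{(Q)}(Q'-Q)-Dp^{(Q')}(0)\big|\leq C\rho^{d-i+\alpha}.
\end{equation}
\end{lemma}

\begin{proof}
In $C(Q',\rho)$ we have $|v^{(Q)}-v^{(Q')}|\leq\Lambda\rho^\alpha M(Q',\rho)\leq C\rho^{d+\alpha}$. By \eqref{e:expand} at $Q$ and at $Q'$, the polynomial $p^{(Q)}(X+Q'-Q)-p^{(Q')}(X)$ is bounded by $C\rho^{d+\alpha}$ in $C_\rho$. Rescale and use the equivalence of norms on polynomials of degree at most $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:unique}]
The case $i=d$ of \eqref{e:compatible} says that $Q\mapsto p^{(Q)}$ is $\alpha$-H\"older on $\Gamma_d$. Only the convergence of sets remains to be proved.

By \eqref{e:expand}, the functions $v_i(X)=r_i^{-d}v^{(Q_i)}(Q_i+r_i\cdot X)$ converge locally uniformly to $p^{(Q)}$. By Lemma \ref{l:dimension}, on any fixed bounded set the zeros of $v_i$ coincide with $r_i^{-1}\cdot(\Gamma-Q_i)$ for large $i$. Limits of zeros of $v_i$ are zeros of $p^{(Q)}$. Conversely, $p^{(Q)}$ changes sign in every cylinder about any of its zeros, so such a cylinder contains a zero of $v_i$ for large $i$. By compactness, the zero sets converge in the Attouch--Wets topology.
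\end{proof}

\section{Higher order rectifiability of the strata}\label{s:rect}

We follow the outline of \cite[\S7]{BET}. The distinction between the two kinds of singular points is familiar from the parabolic Signorini problem \cite{DGPT}.

Fix $1\leq d<\infty$ and $Q_0\in\Gamma_d\cap C_1$. Choose $j$ and coordinates $x=(y,z)$ as in Theorem \ref{t:singular}. Below, $Q=(y,z,t)$ and $Q'=(y',z',t')$ are points of $\Gamma_d$ in a small neighborhood of $Q_0$, and $\rho=\|Q-Q'\|$.

\begin{lemma}\label{l:graph}
There are matrices $A^{(Q)}$ such that
\begin{equation}\label{e:graph}
|A^{(Q)}-A^{(Q')}|\leq C\rho^\alpha,\qquad|z'-z-A^{(Q)}(y'-y)|\leq C\rho^{1+\alpha},
\end{equation}
where $C$ may depend on $Q_0$. Near $Q_0$, the set $\Gamma_d$ lies in a graph $z=\varphi(y,t)$ with $\varphi\in\Cp{1+\alpha}$. The projection of this part of $\Gamma_d$ to the $(y,t)$ variables is bi-Lipschitz for the parabolic metrics.
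\end{lemma}

\begin{proof}
If $D$ has order $d-1$, then $Dp^{(Q)}(x,t)=\ell_D^{(Q)}\cdot x$ for some vector $\ell_D^{(Q)}$. The polynomial $\partial_ep^{(Q)}$ is homogeneous of degree $d-1$. It therefore vanishes if and only if $e\perp\ell^{(Q)}_D$ for all such $D$. So we can choose $n-j$ derivatives $D$ for which the vectors $\ell_D^{(Q_0)}$ form a basis of $\{0\}\times\RR^{n-j}$.

Let $(B_1^{(Q)}\ B_2^{(Q)})$ be the matrix with the corresponding rows $\ell_D^{(Q)}$, split according to $x=(y,z)$. It is $\alpha$-H\"older in $Q$, and $B_2^{(Q)}$ is uniformly invertible near $Q_0$. The case $i=d-1$ of \eqref{e:compatible} gives
$$|B_1^{(Q)}(y'-y)+B_2^{(Q)}(z'-z)|\leq C\rho^{1+\alpha}.$$
Thus \eqref{e:graph} holds with $A=-B_2^{-1}B_1$. For small $\rho$, it implies $\rho\leq C\|(y'-y,t'-t)\|$. So the projection is bi-Lipschitz, and Lemma \ref{l:whitney} provides $\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:singular}]
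Suppose that $p^{(Q_0)}$ does not depend on $t$. Then it is harmonic of degree at least two, so it is not a function of one variable. Hence $j\leq n-2$, and Lemma \ref{l:graph} proves (1).

Suppose that $p^{(Q_0)}$ depends on $t$. Being caloric, it also depends on $x$, so $j\leq n-1$. Choose $D$ of order $d-2$ with $D\partial_tp^{(Q_0)}\neq0$, and write
$$Dp^{(Q)}(x,t)=c^{(Q)}t+q^{(Q)}(x),$$
where $q^{(Q)}$ is a quadratic form. Near $Q_0$, the number $|c^{(Q)}|$ is bounded below. Applying \eqref{e:compatible} to $D$ and to $\nabla D$ gives
$$|c^{(Q)}(t'-t)+q^{(Q)}(x'-x)|\leq C\rho^{2+\alpha},\qquad|(\nabla q^{(Q)})(x'-x)|\leq C\rho^{1+\alpha}.$$
By Euler's identity, the second estimate implies $|q^{(Q)}(x'-x)|\leq C\rho^{2+\alpha}$. Hence $|t'-t|\leq C\rho^{2+\alpha}$. Together with \eqref{e:graph}, this gives $\rho\leq C|y'-y|$ for small $\rho$.

Thus near $Q_0$ the projection of $\Gamma_d$ to $y$ is bi-Lipschitz, and $|t'-t|\leq C|y'-y|^{2+\alpha}$. Apply the classical Whitney extension theorem \cite[Ch.~VI, \S2]{Stein} to the jets $(z,A^{(Q)})$ and $(t,0,0)$. It gives $\varphi\in C^{1,\alpha}$ and $\psi\in C^{2,\alpha}$, which proves (2).

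Countably many of these neighborhoods cover each $\Gamma_d$. In each of them, $\Gamma_d$ is bi-Lipschitz to a bounded subset of $\RR^j\times\RR$ with $j+2\leq n$, or of $\RR^j$ with $j\leq n-1$. This gives the statement on Hausdorff measure. The bound on the set of times follows from $|t'-t|\leq C|y'-y|^{2+\alpha}$.
\end{proof}

\section{Regularity of the regular set}\label{s:higher}

\begin{proof}[Proof of Theorem \ref{t:regular}]
\emph{Step 1: $\Gamma_1$ has full measure.} The set $\Gamma\cap\{\ord\geq3\}\cap C_1$ is covered by $O(r^{-n-2})$ cylinders of radius $r$ centered on it. By \eqref{e:sub} and \eqref{e:expand}, each has $\omega^+$ measure $O(r^{n+3})$. So the set is null. By \S\ref{s:rect}, $\Gamma_2$ is locally covered by $O(r^{-n})$ cylinders of measure $O(r^{n+2})$, so it is null too. Since $\Gamma$ is the support of $\omega^+$, the set $\Gamma_1$ is dense.

\emph{Step 2: the graph.} Let $Q_0\in\Gamma_1$. Translate $Q_0$ to the origin and rotate so that $p^{(Q_0)}$ is a multiple of $x_n$. Write $x=(y,x_n)$. Near $Q_0$ we have $\{u=0\}=\Gamma=\Gamma_1$, and by Lemma \ref{l:graph} this set lies in a $\Cp{1+\alpha}$ graph $x_n=\varphi(y,t)$. If $r$ is small and $\|(y,t)\|<r$, then $u(y,r,t)$ and $u(y,-r,t)$ have opposite signs, by \eqref{e:expand}. So each of these vertical segments contains a zero, and $\Gamma$ fills the graph.

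\emph{Step 3: higher order expansions.} Suppose that $h\in\Cp{k+\alpha}$. Let $Q\in\Gamma_1$ be close to $Q_0$, and translate $Q$ to the origin. All bounds and neighborhoods below are uniform in $Q$. We claim that for $1\leq i\leq k+1$ there are a polynomial $P$ and a smooth function $q$, with $q(0)=h(Q)$, such that
\begin{equation}\label{e:higher}
|qu^+-u^--P|\leq C\|X\|^{i+\alpha}\quad\text{near the origin}.
\end{equation}
The derivatives of $P$ and $q$ of each order are uniformly bounded. Since $u=O(\|X\|)$, any such $P$ satisfies $P=p^{(Q)}+O(\|X\|^2)$.

The case $i=1$ is \eqref{e:expand}. Assume \eqref{e:higher} for some $i\leq k$, and put $T=P/q$. Taking positive parts in \eqref{e:higher}, and also restricting it to $\Gamma$, we get
\begin{equation}\label{e:T}
u^+=T^++e\ \text{ with }|e|\leq C\|X\|^{i+\alpha},\qquad|T|\leq C\|X\|^{i+\alpha}\ \text{ on }\Gamma.
\end{equation}
The linear part $\ell=p^{(Q)}/h(Q)$ of $T$ has gradient bounded above and below. Let $h_Q$ be the Taylor polynomial of $h$ of degree $i$. We look for a polynomial $a$ of degree at most $i-1$ such that $\tilde q=h_Q+aT$ satisfies
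\begin{equation}\label{e:N}
\mathcal N\tilde q:=2\nabla T\cdot\nabla\tilde q+TH\tilde q=O(\|X\|^i).
\end{equation}
If $a_l$ is a homogeneous polynomial of degree $l$, then
$$\mathcal N(a_lT)=H(\ell^2a_l)+O(\|X\|^{l+1}).$$
The map $a_l\mapsto H(\ell^2a_l)$ sends homogeneous polynomials of degree $l$ to themselves, and it is injective. To see this, rotate so that $\ell$ is a multiple of $x_n$. If $x_n^\nu b(y,t)$ is the lowest power of $x_n$ in $\ell^2a_l\neq0$, then $\nu\geq2$, and the lowest power in $H(\ell^2a_l)$ is $\nu(\nu-1)x_n^{\nu-2}b$. So the map has a uniformly bounded inverse. Choosing $a_0,\dots,a_{i-1}$ in turn, we remove the Taylor terms of $\mathcal N\tilde q$ of degrees $0,\dots,i-1$. This gives \eqref{e:N}.

Put $\tilde v=\tilde qu^+-u^-$. By \eqref{e:T},
\begin{align*}
H\tilde v&=(\tilde q-h)\omega^++2\dv(u^+\nabla\tilde q)-(\Delta\tilde q+\partial_t\tilde q)u^+\\
&=(\tilde q-h)\omega^++1_{\{T>0\}}\mathcal N\tilde q+2\dv(e\nabla\tilde q)-(\Delta\tilde q+\partial_t\tilde q)e.
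\end{align*}
We have $|\tilde q-h|\leq Cr^{i+\alpha}$ on $\Gamma\cap C_r$, and $u^+\leq Cr$ in $C_r$. By Lemma \ref{l:replace}, $\tilde v$ is within $Cr^{i+1+\alpha}$ of a caloric function in $C_r$, for all small $r$. Lemma \ref{l:taylor}, after a fixed rescaling, yields \eqref{e:higher} for $i+1$.

\emph{Step 4: conclusion.} Take $i=k+1$. Then $|P|\leq C\|X\|^{k+1+\alpha}$ on $\Gamma$, and $|\partial_{x_n}P(0)|$ is bounded below. By the implicit function theorem, $\{P=0\}$ is near $Q$ the graph of a function $\varphi_Q$ with uniformly bounded derivatives of each order. On $\Gamma$, the quantities $\|X\|$ and $\|(y,t)\|$ are comparable. Hence $|\varphi-\varphi_Q|\leq C\|(y,t)\|^{k+1+\alpha}$ in the coordinates centered at $Q$. Since this holds uniformly in $Q$, we conclude that $\varphi\in\Cp{k+1+\alpha}$.
\end{proof}

\section{Ruling out degeneracy via a Weiss type functional}\label{s:weiss}

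The main result of this section is the following.

\begin{proposition}\label{p:ucp}
In the setting of \S\ref{s:start}, suppose that $\alpha=1/2$ and $\ord(0)=\infty$. Then $u(x,0)=0$ for all $x$ near $0$.
\end{proposition}

We work in $\{t<0\}$ and write
$$s=-t,\qquad\sigma=-\log s,\qquad\xi=x/\sqrt s.$$
The proof uses two large parameters, $\tau$ and $K$. The constants $C$ depend only on $n$ and $\Lambda$.

\subsection{Gluing jump functions}

Define the local scale
$$\varepsilon(X)=\frac{s}{(\tau s+|x|^2)^{1/2}},\qquad\text{so that}\quad\frac{s}{\varepsilon^2}=\tau+|\xi|^2\quad\text{and}\quad\varepsilon\leq\Big(\frac s\tau\Big)^{1/2}.$$
On $C(X,20\varepsilon(X))$, both $s$ and $\tau s+|x|^2$ vary by a factor $1+O(1/\tau)$. We take $\tau$ so large that
\begin{equation}\label{e:slow}
\tfrac12\varepsilon(X)\leq\varepsilon(Y)\leq2\varepsilon(X)\quad\text{for }Y\in C(X,20\varepsilon(X)).
\end{equation}
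On the set $R=\{|x|<3,\ 0<s<1\}$, put
$$M^*(X)=M(X,4\varepsilon(X)),\qquad v=hu^+-u^-.$$
Note that $|u|\leq M^*\leq1$ and $|u|\leq\Lambda|v|$.

\begin{lemma}\label{l:glue}
There is a smooth function $V$ on $R$ such that
$$|V-v|\leq C\varepsilon^{1/2}M^*,\qquad|HV|\leq C\varepsilon^{-3/2}M^*,\qquad|V|+\varepsilon|\nabla V|\leq CM^*.$$
\end{lemma}

\begin{proof}
Choose a maximal family of points $X_i\in R$ for which the cylinders $C(X_i,\varepsilon_i/10)$ are disjoint, where $\varepsilon_i=\varepsilon(X_i)$. By \eqref{e:slow}, the cylinders $C(X_i,\varepsilon_i/2)$ cover $R$, and the cylinders $C(X_i,\varepsilon_i)$ have bounded overlap. So there is a smooth partition of unity $\{\chi_i\}$ on $R$ with
$$\spt\chi_i\subset C(X_i,\tfrac34\varepsilon_i),\qquad\varepsilon_i|\nabla\chi_i|+\varepsilon_i^2|H\chi_i|\leq C.$$
Let $g_i$ be the caloric function given by \eqref{e:almost} for $v^{(X_i)}$ in $C(X_i,\varepsilon_i)$. By \eqref{e:h},
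$$|g_i-v|\leq2\Lambda\varepsilon_i^{1/2}M(X_i,\varepsilon_i)\quad\text{in }C(X_i,\varepsilon_i).$$
Set $V=\sum_i\chi_ig_i$.

Fix $X\in R$, and write $\varepsilon=\varepsilon(X)$. Whenever $X\in\spt\chi_i$, \eqref{e:slow} gives
$$C(X,\varepsilon/8)\subset C(X_i,\varepsilon_i)\subset C(X,4\varepsilon).$$
Hence $|g_i-v|\leq C\varepsilon^{1/2}M^*(X)$ and $|g_i|\leq CM^*(X)$ in $C(X,\varepsilon/8)$. This proves the first estimate and, by interior estimates for $g_i$, the third.

Now fix one index $l$ with $X\in\spt\chi_l$. Since $\sum\chi_i=1$, at $X$ we have
$$HV=\sum_i\big[(g_i-g_l)H\chi_i+2\nabla\chi_i\cdot\nabla(g_i-g_l)\big].$$
Each relevant difference $g_i-g_l$ is caloric and bounded by $C\varepsilon^{1/2}M^*(X)$ in $C(X,\varepsilon/8)$. The second estimate follows.
\end{proof}

\subsection{A Weiss type formula with variable homogeneity}

Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_2$ denote the inner product and norm of $L^2(e^{-|\xi|^2/4}d\xi)$. The operator $\LL=-\Delta_\xi+\frac12\xi\cdot\nabla_\xi$ is self-adjoint on this space, and $-sH=\partial_\sigma+\LL$. Given functions $f(x,t)$ and $\Psi(\sigma)$, put
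$$m=\Psi',\qquad F=e^\Psi f,\qquad W(\sigma)=\|\nabla_\xi F\|_2^2-m\|F\|_2^2=\langle(\LL-m)F,F\rangle.$$
For $\Psi=d\sigma/2$, this is the parabolic Weiss functional of homogeneity $d$.

\begin{lemma}\label{l:weiss}
Let $f$ be smooth in $\{t<0\}$ and vanish when $|x|$ or $s$ is large. Suppose that $W(\sigma)\to0$ as $\sigma\to\infty$, and that $m'\geq0$. Then
$$\int\big(m'\|F\|_2^2+\|(\LL-m)F\|_2^2\big)\,d\sigma\leq\int\|e^\Psi sHf\|_2^2\,d\sigma.$$
\end{lemma}

\begin{proof}
Put $E=-e^\Psi sHf$. Then $\partial_\sigma F=E-(\LL-m)F$, and therefore
\begin{align*}
W'&=-m'\|F\|_2^2-2\|(\LL-m)F\|_2^2+2\langle(\LL-m)F,E\rangle\\
&\leq-m'\|F\|_2^2-\|(\LL-m)F\|_2^2+\|E\|_2^2.
\end{align*}
Integrate in $\sigma$.
\end{proof}

\subsection{Proof of Proposition \ref{p:ucp}}

Let $K\geq4$. We choose
$$\Psi=\tau\sigma+2K\tau^{3/2}s^{1/2},\qquad m=\tau-K\tau^{3/2}s^{1/2},\qquad m'=\tfrac12K\tau^{3/2}s^{1/2},$$
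and we work in the nested regions
\begin{gather*}
D^-=\{|x|<\tfrac12,\ 0<K^2\tau s<\tfrac14\},\qquad D=\{|x|<1,\ 0<K^2\tau s<\tfrac12\},\\
D^+=\{|x|<2,\ 0<K^2\tau s<1\}.
\end{gather*}
Put $\delta=(s/\tau)^{1/4}$ and $\lambda=\delta(\tau+|\xi|^2)$. In $D^+$ we have
\begin{equation}\label{e:parameters}
0\leq m\leq\tau,\qquad0\leq\Psi-\tau\sigma\leq2\tau,\qquad\varepsilon\leq\delta^2\leq\frac1K,\qquad\delta^2\tau^2=\frac{2m'}{K}.
\end{equation}
The last identity is where the exponent $1/2$ matters. Define
$$d\mu=e^{2\Psi}e^{-|\xi|^2/4}\,d\xi\,d\sigma=\varrho\,dx\,dt,\qquad\varrho=e^{2\Psi}s^{-n/2-1}e^{-|x|^2/4s},$$
and
$$I=\int_{D^-}\lambda^2(M^*)^2\,d\mu,\qquad J=\int_{D^+\setminus D^-}(1+\lambda^2)\,d\mu.$$

Since $\ord(0)=\infty$ and $\varepsilon(X)\leq\|X\|$, for every $\gamma>0$ we have
\begin{equation}\label{e:flat}
M^*(X)\leq C_\gamma\|X\|^\gamma\leq C_\gamma e^{-\gamma\sigma/2}(1+|\xi|)^\gamma.
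\end{equation}
In particular $I<\infty$.

\smallskip
\emph{Step 1: estimate for $V$.} Let $\eta=\zeta(x)\theta(K^2\tau s)$, where $\zeta$ and $\theta$ are fixed smooth cutoffs such that $\eta=1$ in $D$ and $\eta=0$ in $\{t<0\}\setminus D^+$. Put $f=\eta V$. By Lemma \ref{l:glue} and \eqref{e:flat}, $W(\sigma)\to0$ as $\sigma\to\infty$, so Lemma \ref{l:weiss} applies.

By Lemma \ref{l:glue}, $s|HV|\leq C(\tau+|\xi|^2)\varepsilon^{1/2}M^*\leq C\lambda M^*$. The terms in $sHf$ that contain a derivative of $\eta$ vanish outside $D^+\setminus D$. They are bounded by $C(s+K^2\tau s+s/\varepsilon)\leq C$. Hence
$$\int\|e^\Psi sHf\|_2^2\,d\sigma\leq C(I+J).$$
On the other hand, Lemma \ref{l:hermite} and \eqref{e:parameters} give, for each $\sigma$,
$$\|\lambda F\|_2^2\leq C\delta^2\big(\tau^2\|F\|_2^2+\|(\LL-m)F\|_2^2\big)\leq\frac CK\big(m'\|F\|_2^2+\|(\LL-m)F\|_2^2\big).$$
Combining these estimates with Lemma \ref{l:weiss}, we obtain
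\begin{equation}\label{e:V}
\int_D\lambda^2V^2\,d\mu\leq\frac CK(I+J).
\end{equation}

\emph{Step 2: return to $u$.} Let $X\in D^-$. For large $\tau$, the cylinder $C(X,8\varepsilon(X))$ lies in $D$. In $D$ we have $|\nabla\log\varrho|\leq\varepsilon^{-1}$ and, because $0\leq m\leq\tau$, also $|\partial_t\log\varrho|\leq C\varepsilon^{-2}$. So $\lambda^2\varrho$ varies by at most a factor $C$ on this cylinder. Since $|u|$ is subcaloric, \eqref{e:sub} gives
$$\lambda^2\varrho\,(M^*)^2(X)\leq C\varepsilon(X)^{-n-2}\int_{C(X,8\varepsilon(X))}\lambda^2\varrho\,u^2\,dY.$$
If $Y\in C(X,8\varepsilon(X))$, then $\varepsilon(X)\geq\varepsilon(Y)/2$ and $X\in C(Y,16\varepsilon(Y))$, by \eqref{e:slow}. Integrate over $X\in D^-$ and use Fubini's theorem. With Lemma \ref{l:glue}, \eqref{e:parameters}, and \eqref{e:V}, this gives
$$I\leq C\int_D\lambda^2u^2\,d\mu\leq C\int_D\lambda^2\big(V^2+\varepsilon(M^*)^2\big)\,d\mu\leq\frac CK(I+J).$$
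Now fix $K$ so that $C/K\leq1/2$. Since $I<\infty$, we conclude that $I\leq J$ for all large $\tau$.

\smallskip
\emph{Step 3: letting $\tau\to\infty$.} Put $\kappa=2\tau+n/2+3$, so that $\kappa\leq3\tau$ for large $\tau$. In $D^+$ we have $1+\lambda^2\leq Cs^{-2}$, and hence
$$(1+\lambda^2)\varrho\leq Ce^{4\tau}s^{-\kappa}e^{-|x|^2/4s}.$$
Where $K^2\tau s\geq1/4$, we have $s^{-\kappa}\leq(4K^2\tau)^\kappa$. Where $|x|\geq1/2$, we have
$$s^{-\kappa}e^{-|x|^2/4s}\leq(16\kappa)^\kappa\leq(4K^2\tau)^\kappa.$$
Therefore $J\leq Ce^{4\tau}(4K^2\tau)^\kappa$.

Let $b=e^{-3}/(4K^2)$, and consider
$$G_\tau=\{|x|^2<b,\ b/2<\tau s<b\}\subset D^-.$$
In $G_\tau$ we have $\varrho\geq(\tau/b)^{2\tau}e^{-\tau/2}$, and $\lambda^2\geq\tau(b/2)^{1/2}\geq1$ for large $\tau$. Thus $I\leq J$ implies
$$\int_{G_\tau}u^2\,dx\,dt\leq Ce^{9\tau/2}(4K^2b)^{2\tau}(4K^2\tau)^{n/2+3}=Ce^{-3\tau/2}(4K^2\tau)^{n/2+3}.$$
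The volume of $G_\tau$ is a constant multiple of $1/\tau$. So the mean of $u^2$ over $G_\tau$ tends to zero. By continuity, $u(x,0)=0$ for $|x|^2<b$. \qed

\subsection{End of the proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{t:nondeg}]
If $\omega^+$ is doubling near $Q\in\Gamma$, then $\omega^+(C(Q,r))\geq cr^\gamma$ for some $c,\gamma>0$ and all small $r$. So $Q\notin\Gamma_\infty$, which proves (1).

For (2), note that (H) with $\alpha\geq1/2$ implies (H) with $\alpha=1/2$. Let $O$ be the set of points of the slice $U\cap\{t=t_0\}$ at which the order is infinite. It is relatively closed by Proposition \ref{p:expand}. If $Q'\in O$, then Proposition \ref{p:ucp}, applied at $Q'$, shows that $u$ vanishes on a relatively open part of the slice containing $Q'$. No point $Q''$ of that part has finite order, by \eqref{e:expand} and the fact that $p^{(Q'')}(\cdot,0)\not\equiv0$. So $O$ is also relatively open. It is therefore a union of components of the slice, and $u=0$ on $O$.
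\end{proof}

\begin{proof}[Proof of Corollary \ref{c:domains}]
By the preceding proof, $u$ has finite order at every point of $U$. So $\Gamma=\{u=0\}=\Gamma_1\cup S$, by Lemma \ref{l:dimension}. By \eqref{e:expand}, $u$ takes both signs near each of its zeros.

Almost every point of $\{\pm u>0\}$ belongs to $\Omega^\pm$. Hence $\{\pm u\geq0\}\subset\overline{\Omega^\pm}$. The open set $\Omega^\pm$ does not meet $\overline{\Omega^\mp}$, so $U\cap\Omega^\pm\subset\{\pm u>0\}$. It follows that $U\cap\overline{\Omega^\pm}=\{\pm u\geq0\}$, and thus $U\cap\partial\Omega^+\cap\partial\Omega^-=\{u=0\}$. The remaining assertions follow from Theorems \ref{t:unique}--\ref{t:singular}.
\end{proof}

\appendix

\section{A Hermite estimate and a Whitney extension}

\begin{lemma}\label{l:hermite}
For $F\in C_c^\infty(\RR^n)$, we have $\||\xi|^2F\|_2\leq C_n(\|\LL F\|_2+\|F\|_2)$.
\end{lemma}

\begin{proof}
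The adjoint of $\partial_i$ is $\partial_i^*=-\partial_i+\xi_i/2$. We have $\LL=\sum\partial_i^*\partial_i$ and $[\partial_i,\partial_i^*]=1/2$. The space is the orthogonal sum of the Hermite eigenspaces $E_l$, on which $\LL=l/2$. The operators $\partial_i$ and $\partial_i^*$ map $E_l$ into $E_{l-1}$ and $E_{l+1}$, with norm at most $(1+l)^{1/2}$.

Thus $\xi_i^2=4(\partial_i+\partial_i^*)^2$ is a sum of four operators, each of which shifts $l$ by a fixed amount and has norm at most $C(1+l)$ on $E_l$. Orthogonality gives the estimate for finite Hermite sums. Fatou's lemma gives it in general.
\end{proof}

The next lemma is the first order case of the parabolic Whitney theorem; compare \cite{DGPT}.

\begin{lemma}\label{l:whitney}
Let $E\subset\RR^j\times\RR$ be bounded. Suppose that $\varphi$ and $A$ are defined on $E$ and satisfy
$$|A(Y')-A(Y)|\leq C\|Y'-Y\|^\alpha,\qquad|\varphi(Y')-\varphi(Y)-A(Y)(y'-y)|\leq C\|Y'-Y\|^{1+\alpha}$$
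for all $Y=(y,t)$ and $Y'=(y',t')$ in $E$. Then $\varphi$ has an extension of class $\Cp{1+\alpha}$.
\end{lemma}

\begin{proof}
By continuity we may assume that $E$ is closed. Put $\ell_Y(y',t')=\varphi(Y)+A(Y)(y'-y)$. The hypotheses give $|\ell_Y-\ell_{Y'}|\leq C\rho^{1+\alpha}$ in $C(Y,\rho)$ whenever $\rho\geq\|Y-Y'\|$. Let $\{\chi_i\}$ be a Whitney partition of unity for the complement of $E$ in the parabolic metric. Choose $Y_i\in E$ nearest to $\spt\chi_i$, and define $\varphi=\sum\chi_i\ell_{Y_i}$ off $E$.

Let $Z\notin E$ have distance $\rho$ from $E$, attained at $Y$. Since $\varphi-\ell_Y=\sum\chi_i(\ell_{Y_i}-\ell_Y)$, we have
$$|\varphi-\ell_Y|+\rho|\nabla(\varphi-\ell_Y)|+\rho^2(|\nabla^2\varphi|+|\partial_t\varphi|)\leq C\rho^{1+\alpha}\quad\text{in }C(Z,\rho/2).$$
It follows that $|\varphi(X)-\ell_{Y'}(X)|\leq C\|X-Y'\|^{1+\alpha}$ for all $X$ and all $Y'\in E$. At $Z\notin E$, the spatial Taylor polynomial of degree one approximates $\varphi(X)$ up to $C\|X-Z\|^{1+\alpha}$. This follows from Taylor's theorem if $\|X-Z\|<\rho/2$, and from comparison with $\ell_Y$ otherwise.
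\end{proof}

\end{document}
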